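\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}{Question}
\newcommand{\aext}{\mathrm{ae}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\tO}{\tilde{O}}

\begin{document}
\title{Lipschitz Extension from Finite Sets and the Cost of Labeling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the Lipschitz extension problem we are given a metric space $M$, a subset
$T\subseteq M$ of $n$ points, and a $1$-Lipschitz map from $T$ to a Banach
space. The goal is to extend the map to $M$ with a small Lipschitz constant.
Let $\aext(n)$ be the best constant that can always be achieved. Its growth has
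been studied since the work of Johnson, Lindenstrauss and Schechtman in the
1980s. The best bounds known are $O(\log n/\log\log n)$, due to Lee and Naor,
and $\Omega(\sqrt{\log n})$, due to Naor and Rabani. They leave open whether
$O(\sqrt{\log n})$, which suffices for Hilbert space, suffices for every
Banach space.

We show that it does not: $\aext(n)\ge(\log n)^{2/3}/(\log\log n)^{O(1)}$. The
same lower bound holds for the worst-case ratio between the earthmover and
metric relaxations of $0$-Extension. The proof views an extension as a
fractional labeling by bit vectors, and in part resembles an argument that Chekuri and
Madan used to compare label and distance relaxations of directed Multicut.
\end{abstract}

\section{Introduction}

The \emph{absolute extendability constant} $\aext(n)$ is the infimum of the
numbers $\alpha$ with the following property: for every metric space $M$, every
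$T\subseteq M$ with $|T|\le n$, and every Banach space $Y$, each $1$-Lipschitz
map $T\to Y$ extends to an $\alpha$-Lipschitz map $M\to Y$.

We briefly recall what is known. Johnson and Lindenstrauss \cite{JL84},
following Marcus and Pisier \cite{MP84}, showed that $\alpha=O(\sqrt{\log n})$
suffices when $Y$ is a Hilbert space. Their dimension reduction lemma was proved
for this purpose. For general $Y$, Johnson, Lindenstrauss and Schechtman
\cite{JLS86} proved $\aext(n)=O(\log n)$, and Lee and Naor \cite{LN05} improved
this to $O(\log n/\log\log n)$. The lower bound
$\Omega(\sqrt{\log n/\log\log n})$ of \cite{JL84} stood for three decades, until
Naor and Rabani \cite{NR17} raised it to $\Omega(\sqrt{\log n})$. Recently Naor
\cite{Naor26} proved an extension theorem that gives vertex cut sparsifiers of
quality $O(\sqrt{\log n})$. Thus the exponent $1/2$ occurs in the upper bounds
for special targets, and no lower bound has exceeded it.

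\begin{question}\label{q:ae}
Is $\aext(n)=O(\sqrt{\log n})$, or at least $(\log n)^{1/2+o(1)}$?
\end{question}

\medskip\noindent
{\bf Distances and labels:} There is a closely related question about linear
programs. In $0$-Extension \cite{Kar98} the input is an edge-weighted graph, a
set $T$ of $n$ terminals, and a metric on $T$. Each vertex is to be assigned a
terminal, with terminals assigned to themselves, so as to minimize the weighted
sum of the resulting edge lengths. The problem has two standard relaxations.
The \emph{distance LP}, or metric relaxation, optimizes over all semimetrics
that extend the metric on $T$. The \emph{label LP}, or earthmover relaxation
\cite{CKNZ04}, gives each vertex a distribution over $T$ and charges each edge
the transportation cost between the distributions at its ends.

Chekuri and Madan \cite{CM16} compared the two kinds of relaxation for Multicut.
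They showed that in directed graphs a distance solution can be converted into a
labeling at no cost, and pointed out that undirected graphs behave differently.
For $0$-Extension the conversion can cost a factor of $\Omega(\sqrt{\log n})$,
and this is the phenomenon behind the lower bound in \cite{NR17}.

\begin{question}\label{q:lp}
For $0$-Extension, is the value of the label LP always at most
$O(\sqrt{\log n})$ times the value of the distance LP?
\end{question}

These questions differ from those about integrality gaps. Both relaxations have
gap $O(\log n/\log\log n)$ \cite{CKR05,FHRT03}. The lower bounds of
$\Omega(\sqrt{\log n})$ in \cite{CKR05,KKMR09} were improved by Schwartz and Tur
\cite{ST21} to $\Omega(\log^{2/3}n)$ for the distance LP, and by Chen and Zhu
\cite{CZ26} to $\Omega(\log^{1-\epsilon}n)$ for the label LP. Those results rule
out cheap \emph{integral} labelings. To answer our questions in the negative one
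has to rule out cheap \emph{fractional} labelings, and for Question~\ref{q:ae}
even labelings with negative weights.

\subsection{Our Results}

We answer both questions in the negative.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all sufficiently large $n$,
\[
\aext(n)\ \ge\ \frac{(\log n)^{2/3}}{(\log\log n)^{C}}.
\]
\end{theorem}

\begin{theorem}\label{thm:lp}
For all sufficiently large $n$ there is a $0$-Extension instance with at most
$n$ terminals on which the value of the label LP exceeds that of the distance LP
by a factor of at least $(\log n)^{2/3}/(\log\log n)^{C}$.
\end{theorem}

We do not determine the exact growth of $\aext(n)$. The upper bound of
\cite{LN05} remains the best known.

\medskip\noindent
{\bf Techniques:} Our proof has a parallel in the labeling view of \cite{CM16}. There a label
is a bit vector, an edge pays for the change in the marginal of any one bit, and
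these changes telescope along a path from a place where the bit must be $1$ to a
place where it must be $0$. Our labels also contain bit vectors. We arrange for
an edge to pay for the marginals of about $m$ bits \emph{together}, and this
yields a lower bound of about $m$.

We call the bits \emph{lamps}. A \emph{marker} moves in a graph of large girth.
As it moves, each lamp performs its own random walk on the depths
$0,1,\dots,m$, and a lamp can be toggled only at depth $0$. Suppose that a
labeling randomizes the lamps at depth $0$ and remembers those at depth $m$.
Then the marginals must change at some depth in between. If this happens at
depth less than $\sqrt m$, then at least about $m$ lamps cross that depth in each
step, and each is paid for. If it happens deeper, fewer lamps cross, but the
marker needs a long trip to reach them. About $m^{3/2}$ lamps suffice for this,
which explains the exponent $2/3$.

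A labeling could avoid this cost by forgetting all the lamps. We therefore use
$O(\log m)$ copies of the gadget, at geometrically growing scales. The marker and
the deepest lamps of one copy decide which lamps of the next copy are toggled,
and so forgetting one copy forces a labeling to randomize the next.

We borrow several ideas. Attaching the terminals by long pendant edges
comes from \cite{CKR05,NR17}, and the use of the transportation norm as the
target is standard; see \cite{NR17}. The need for an instance that is hard at
many scales was stressed in \cite{ST21}. Our gadget resembles the permutational
wreath products studied in \cite{BE12,AV17}.

\medskip\noindent
{\bf Organization:} Section~\ref{sec:labels} reduces both theorems to a
statement about labelings. Section~\ref{sec:construction} describes the
construction, and Section~\ref{sec:lower} proves the lower bound. The
probabilistic estimates are in Appendix~\ref{sec:good}.

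\section{Extensions as labelings}\label{sec:labels}

Let $X$ be a finite connected graph with positive edge lengths and shortest path
metric $d_X$, and let $m>0$. Attach a new terminal to each vertex by a pendant
edge of length $m$. Let $M$ be the resulting graph, with its shortest path
metric, and let $T$ be the set of terminals. We identify $T$ with $X$ as a set,
so that distinct terminals $t,t'$ are at distance $2m+d_X(t,t')$.

For $\varphi:T\to\mathbb R$, let $\Lip(\varphi)$ be its Lipschitz constant in
this metric, and let $\Lip_X(\varphi)$ be its Lipschitz constant with respect to
$d_X$. The latter can be checked one edge at a time. We have
\begin{equation}\label{eq:lip}
\Lip(\varphi)\le\min\{\Lip_X(\varphi),\ \|\varphi\|_\infty/m\}.
\end{equation}
Let $Y$ be the space of signed measures on $T$ of total mass $0$, with the norm
$\|\nu\|=\sup\{\nu(\varphi):\Lip(\varphi)\le1\}$. Here
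$\nu(\varphi)=\sum_t\nu(t)\varphi(t)$.

A \emph{labeling} assigns to each $x\in X$ a signed measure $z_x$ on $T$ of total
mass $1$. Its \emph{stretch} is the least $\alpha\ge1$ such that, for all
$\varphi$,
\begin{align}
|z_x(\varphi)-z_{x'}(\varphi)|&\le\alpha\,\ell\,\Lip(\varphi)
 &&\text{for each edge $xx'$ of $X$ of length $\ell$,}\label{eq:edge}\\
|z_x(\varphi)-\varphi(x)|&\le\alpha\,m\,\Lip(\varphi)
 &&\text{for each $x\in X$.}\label{eq:pendant}
\end{align}
By \eqref{eq:lip} and \eqref{eq:pendant},
\begin{equation}\label{eq:sup}
|z_x(\varphi)|\le2\alpha\|\varphi\|_\infty .
\end{equation}

The main technical result is the following.

\begin{theorem}\label{thm:stretch}
For every sufficiently large even integer $q$, with $m=q^4$, there is a graph
$X$ with $\log|X|=O(q^6\log^2q)$ on which every labeling has stretch at least
$\alpha_q=q^4/(\log q)^{O(1)}$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:lp}]
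Choose an even $q=\Theta((\log n)^{1/6}/(\log\log n)^{1/3})$ with $|X|\le n$. Fix
$t_0\in T$. The map $t\mapsto\delta_t-\delta_{t_0}$ from $T$ to $Y$ is
$1$-Lipschitz. If $f$ is an $\alpha$-Lipschitz extension of it to $M$, then
$z_x=f(x)+\delta_{t_0}$ is a labeling of stretch at most $\alpha$. Hence
$\aext(n)\ge\alpha_q$, which proves Theorem~\ref{thm:main}.

Now let $z$ range over the feasible solutions of the label LP on the graph $M$.
Let $\ell_e$ be the length of an edge $e$, and let $\mathrm{cost}_e(z)$ be the
transportation cost across $e$. This is a convex function of $z$, and it is at
least the norm of the difference of the two distributions. So
$\max_e\mathrm{cost}_e(z)/\ell_e\ge\alpha_q$ for every $z$. By the minimax
theorem there is a distribution $\lambda$ on the edges with
$\sum_e\lambda_e\mathrm{cost}_e(z)/\ell_e\ge\alpha_q$ for every $z$. Give $e$ the
weight $\lambda_e/\ell_e$. The label LP then has value at least $\alpha_q$, while
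the metric of $M$ is a solution of the distance LP of cost at most $1$.
\end{proof}

\section{The construction}\label{sec:construction}

Logarithms are to base $2$. The notation $\tO(\cdot)$ hides a factor
$(\log q)^{O(1)}$, and all implicit constants are absolute. We set
\[
m=q^4,\quad N=q^6,\quad J=\lceil2\log q\rceil,\quad b=\lceil20\log q\rceil,\quad
\Delta=18^b,\quad \varepsilon=2^{-45},\quad \eta=q^{-6}.
\]
Note that $\Delta=q^{O(1)}$ and $q^2\le2^J<2q^2$.

The elements of $[N]$ are called \emph{lamps}, and those of $[N]^b$ are called
\emph{words}. For sets of lamps, $\oplus$ is symmetric difference. For a set $D$
and a word $F$, the set $D\oplus F$ is obtained by toggling the membership of
the entries of $F$ one after another. Each toggle is an insertion or a
\emph{removal}. Thus $|D\oplus F|\le|D|$ exactly when at least $b/2$ of the
toggles are removals.

\subsection{Markers and depths}

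Let $n_i=\lceil m/i\rceil$ for $1\le i\le m$, and let $n_0=n_1+\dots+n_m$. Let
$\Lambda$ be a set of \emph{sites}, of which $n_i$ have \emph{depth} $i$, and put
$\mu_i=n_i/|\Lambda|$. Since $2m\le|\Lambda|=O(m\log m)$,
\begin{equation}\label{eq:mu}
\mu_0=\tfrac12,\qquad\text{and}\qquad
\Omega\Big(\frac1{i\log q}\Big)\le\mu_i\le\frac1i\quad(1\le i\le m).
\end{equation}
Define a symmetric stochastic matrix $P$ on $\Lambda$ as follows. The entry
between a site of depth $i$ and a site of depth $i+1$ is $1/(2n_i)$. The
remaining mass of each row is on the diagonal. Under $P$ the depth goes from $i$
to $i+1$ with probability $\mu_{i+1}/(2\mu_i)\le1/2$ if $i<m$, and from $i$ to
$i-1$ with probability $1/2$ if $i>0$. By Birkhoff's theorem there is a random
permutation $\pi$ of $\Lambda$ with $\Pr[\pi(\sigma)=\sigma']=P(\sigma,\sigma')$.
As $P$ is symmetric, $\pi^{-1}$ has the same property.

By a theorem of Erd\H{o}s and Sachs \cite{ES63}, there is a $\Delta$-regular
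graph $G_0$ with girth more than $10q^5$ and $\Delta^{O(q^5)}$ vertices. Orient
its edges arbitrarily. For each edge $e$ and lamp $s$, choose an independent copy
$\pi_{e,s}$ of $\pi$. The \emph{marker graph} $U$ has vertex set
$V(G_0)\times\Lambda^N$. For each edge $e=(y,y')$ of $G_0$ it joins
$(y,(\sigma_s)_s)$ to $(y',(\pi_{e,s}(\sigma_s))_s)$. The graph $U$ covers $G_0$,
so it is $\Delta$-regular and has girth more than $10q^5$. Also
$\log|U|=O(N\log q)$. We write $\dist$ for the unweighted distance in $U$, which
may be infinite.

For a marker $u=(y,(\sigma_s)_s)$, let $p_s(u)$ be the depth of $\sigma_s$. It
changes by at most $1$ along an edge. Lamp $s$ is \emph{open} at $u$ if
$p_s(u)=0$. For an edge $e$ of $U$, let $Z(e)$ be the set of lamps that have
depth at least $m-1$ at one or both ends of $e$. A \emph{key} is a pair $(e,W)$
with $W\subseteq Z(e)$. Having chosen $U$, we choose an independent uniformly
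random word $F(e,W)$ for each key.

\subsection{States and moves}

The vertices of $X$, called \emph{states}, are the tuples
\[
x=(u_1,\dots,u_J;\ w_1,\dots,w_{J+1}),\qquad u_j\in U,\quad w_j\subseteq[N].
\]
So $\log|X|=O(q^6\log^2q)$. We write $u_j(x)$ and $w_j(x)$ for the coordinates of
$x$. For $j\le J$ let $A_j(x)$ be the set of lamps open at $u_j(x)$, and let
$A_{J+1}(x)=[N]$. The edges of $X$ come from the following moves.

\begin{itemize}
\item \emph{Level $0$.} For each word $F\in A_1(x)^b$ there is a move from $x$
that replaces $w_1$ by $w_1\oplus F$. Its \emph{weight} is $|A_1(x)|^{-b}$.
\item \emph{Level $j$, for $1\le j\le J$.} For each edge $e=u_ju'$ of $U$, let
$F=F(e,w_j\cap Z(e))$. If all entries of $F$ lie in $A_{j+1}(x)$, there is a move
from $x$ that replaces $u_j$ by $u'$ and $w_{j+1}$ by $w_{j+1}\oplus F$. Its
\emph{weight} is $\Delta^{-1}(N/|A_{j+1}(x)|)^b$.
\end{itemize}

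Each move has a reverse move with the same word and weight. A move of level $j$
and its reverse form an edge of length $2^j$. We denote a move by $xx'$ and its
weight by $\omega_{xx'}$. At level $0$, moves with different words are regarded
as different moves. Observe that $u_j$ is changed only at level $j$, and $w_j$
only at level $j-1$.

To make $X$ connected, we also join every two states by a \emph{long} edge of
length $q^{10}$. Whenever we bound $\Lip_X(\varphi)$, we will have
$\|\varphi\|_\infty=\tO(q)$ and the claimed bound will be at least $1/(N2^J)$. So
the long edges never need to be checked.

\subsection{Two tests}\label{sec:tests}

We use two ways of comparing a terminal $t$ with a move $xx'$ of level $j\ge1$.

\medskip\noindent
{\bf The telescoping test:} For $1\le i\le m$ let
$\theta_i=\mu_0+\dots+\mu_{i-1}$. We split the depths into three ranges at
\[
r_0=0,\qquad r_1=q^2\lceil\log q\rceil,\qquad r_2=q^3,\qquad r_3=m.
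\]
For $a\in\{0,1,2\}$ let $\theta^a_i=\theta_i$ if $r_a<i\le r_{a+1}$, and let
$\theta^a_i=0$ for all other integers $i$. Define $g_a$ on $\{0,\dots,m\}$ by
$g_a(0)=0$ and
\begin{equation}\label{eq:g}
g_a(i)-g_a(i-1)=\frac{2\theta^a_i}{N\mu_i}=O\Big(\frac{i\log q}{N}\Big).
\end{equation}
For $D\subseteq[N]$ and adjacent markers $u,u'$, put
\[
S_a(D;u,u')=\sum_{s\in D}\big(g_a(p_s(u'))-g_a(p_s(u))\big).
\]
Let $V_a$ be $S_a$ truncated to $[-C_a,C_a]$, where $C_0=C_1=\log^2q$ and
$C_2=q\log^2q$. Let $V=V_0+V_1+V_2$. Then $V(D;u',u)=-V(D;u,u')$ and
$|V|=\tO(q)$. The increments \eqref{eq:g} are chosen so that, on average over
$u'$, the value $V$ is close to the density of $D$ minus its density at depth
$m$. We also set $\tau_1=q^4$ and $\tau_2=q^5$. For $a\in\{1,2\}$,
\begin{equation}\label{eq:scales}
\frac{r_a^2}{\tau_a}\ge\log^2q,\qquad \frac{C_a}{\tau_a}=\tO(1/m),\qquad
\frac{\tau_a}{r_aN}\le\frac1m .
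\end{equation}

\medskip\noindent
{\bf The key test:} Let $F$ be the word of the move $xx'$, and let
$D=w_{j+1}(x)\oplus w_{j+1}(t)$. The ball of radius $m/8$ around $v_0=u_j(t)$ in
$U$ is a tree. Label each of its edges $e$ with the word $F(e,w_j(t)\cap Z(e))$.
For $v$ in the ball, let $[v_0,v]$ be the path from $v_0$ to $v$, and let $D_v$
be obtained from $D$ by applying the labels along this path. We say that $t$ is
\emph{behind} $xx'$ if
\[
|D_v\oplus F|>\min_{v'\in[v_0,v]}|D_{v'}|\qquad\text{for every $v$ in the ball.}
\]
Informally, $x'$ moves away from $t$, and a short walk from $t$ cannot catch up.

\begin{lemma}\label{lem:separation}
If $t$ is behind $xx'$ and $t'$ is behind the reverse move $x'x$, then
$d_X(t,t')>2^jm/8$.
\end{lemma}

\begin{proof}
Suppose that a path from $t$ to $t'$ has length at most $2^jm/8$. It has no long
edge, and along it the coordinate $u_j$ performs a walk of at most $m/8$ steps.
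A lamp of $w_j$ that is toggled on the path is open at some marker of this walk,
so it has depth at most $m/8$ at all of them. Hence it is not in $Z(e)$ for any
edge $e$ of the walk. It follows that every traversal of $e$ uses the same word,
and that this word is the label of $e$ both for $t$ and for $t'$.

The edges traversed an odd number of times are those of the path $\Pi$ from
$u_j(t)$ to $u_j(t')$. So $w_{j+1}(t')$ is obtained from $w_{j+1}(t)$ by applying
the labels of $\Pi$. Let $D_v$ be defined for $t$ and $xx'$, and $D'_v$ for $t'$
and $x'x$. Then $D'_v=D_v\oplus F$ for all $v\in\Pi$. Since $t$ is behind $xx'$,
we get $\min_\Pi|D'_v|>\min_\Pi|D_v|$. Since $t'$ is behind $x'x$, we get the
opposite strict inequality, a contradiction.
\end{proof}

We say that $t$ is \emph{foreign} to $x$ at level $j$ if
$\dist(u_j(x),u_j(t))>m/8$, or if $w_j(x)\oplus w_j(t)$ contains a lamp of depth
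at least $m-1$ at $u_j(x)$. In either case, none of the $\Delta$ keys
$(e,w_j(x)\cap Z(e))$ with $e\ni u_j(x)$ is used to label the ball of $t$.

\subsection{Good states}

A marker $u$ is \emph{good} if it has the following two properties.
\begin{itemize}
\item[(M1)] For each $i$, the number of lamps of depth $i$ at $u$ is between
$\frac23N\mu_i$ and $2N\mu_i$. In particular, at least $N/3$ lamps are open.
\item[(M2)] Let $a\in\{1,2\}$, and take any subtree of $U$ that contains $u$ and
has $\tau$ edges, where $1\le\tau\le2\tau_a$. Then
$\sum_s p_s(u)^2\le4\tau^2\log^2q$, where the sum is over the lamps $s$ with
$p_s(u)\ge r_a$ that are open somewhere in the subtree.
\end{itemize}
A state $x$ is \emph{$0$-good} if $u_1(x)$ satisfies (M1). For $1\le j\le J$, it
is \emph{$j$-good} if $u=u_j(x)$ is good and the following hold. Sums are over
the level $j$ moves from $x$, and $u'=u_j(x')$.
\begin{itemize}
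\item[(G1)] Each weight $\omega_{xx'}$ is at most $\eta$, and
$|\sum_{x'}\omega_{xx'}-1|\le\eta$.
\item[(G2)] For every $D\subseteq[N]$,
\[
\Big|\sum_{x'}\omega_{xx'}V(D;u,u')-\frac{|D|}N
+\frac{|\{s\in D:p_s(u)=m\}|}{N\mu_m}\Big|\le\frac1m .
\]
\item[(G3)] If $t$ is foreign to $x$ at level $j$ and
$|w_{j+1}(x)\oplus w_{j+1}(t)|\le\varepsilon N$, then $t$ is behind all the moves
$xx'$ except for a set of total weight at most $\eta$.
\end{itemize}
A state is \emph{$j$-typical} if it and all its level $j$ neighbors are $j$-good.

\begin{lemma}\label{lem:good}
The permutations and words can be chosen so that, for each $0\le j\le J$, all but
a $q^{-\omega(1)}$ fraction of the states are $j$-typical.
\end{lemma}

The proof is in Appendix~\ref{sec:good}. We fix such a choice.

\section{Lower bound on the stretch}\label{sec:lower}

In this section we prove Theorem~\ref{thm:stretch}. Fix a labeling $z$ of stretch
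$\alpha$. For a family $H=(H_x)_{x\in X}$ of functions on $T$, put
$\langle H\rangle=\Ex_x[z_x(H_x)]$, where $x$ is uniform. We call $H$
\emph{negligible} if $|\langle H\rangle|=\tO(\alpha/m)$. We omit the subscript
$x$ and the argument $t$ when they are clear.

Let $\chi(y)$ equal $1$ for $y\le1$, equal $0$ for $y\ge2$, and be linear in
between. For $1\le j\le J+1$ define
\[
\rho_j=\frac{|w_j(x)\oplus w_j(t)|}{N},\qquad c_j=\chi(4\rho_j/\varepsilon),
\qquad \Psi_j=\prod_{i=j}^{J+1}c_i .
\]
Thus $c_j=1$ if $\rho_j\le\varepsilon/4$, and $c_j=0$ if $\rho_j\ge\varepsilon/2$.
Only moves of level $j-1$ change $w_j$, and each toggles $b$ lamps. So, as
functions of $t$,
\begin{equation}\label{eq:cut}
\Lip_X(\rho_j),\ \Lip_X(c_j),\ \Lip_X(\Psi_j)=\tO\big(1/(N2^j)\big).
\end{equation}
We will see that $\langle\Psi_{J+1}\rangle$ is close to $1$, while $\Psi_1$ and
all the differences $\Psi_{j+1}-\Psi_j$ are negligible.

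\subsection{Divergences are negligible}

The following lemma takes the place of summing edge inequalities along a path.

\begin{lemma}\label{lem:div}
Fix a level $j\ge0$. Suppose that for each level $j$ move $xx'$ between $j$-good
states we have a function $\varphi_{xx'}$ on $T$ with
$\|\varphi_{xx'}\|_\infty=\tO(q)$ and $\Lip(\varphi_{xx'})=\tO(1/(m2^j))$. Set
$\varphi_{xx'}=0$ for the other level $j$ moves, and let
\[
\dv_x=\sum_{x'}\omega_{xx'}(\varphi_{xx'}-\varphi_{x'x}).
\]
If $\|H_x\|_\infty\le q^{O(1)}$ for all $x$, and $\|H_x-\dv_x\|_\infty=\tO(1/m)$
for all $j$-typical $x$, then $H$ is negligible.
\end{lemma}

\begin{proof}
The weights are symmetric, and they sum to at most $2$ at a good state. By
\eqref{eq:edge},
\[
|\langle\dv\rangle|=\Big|\Ex_x\sum_{x'}\omega_{xx'}
\big(z_x(\varphi_{xx'})-z_{x'}(\varphi_{xx'})\big)\Big|=\tO(\alpha/m).
\]
Also $\|\dv_x\|_\infty=\tO(q)$ for all $x$. By \eqref{eq:sup}, the typical states
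contribute $\tO(\alpha/m)$ to $|\langle H-\dv\rangle|$. By \eqref{eq:sup} and
Lemma~\ref{lem:good}, the other states contribute $\alpha q^{-\omega(1)}$.
\end{proof}

\begin{lemma}\label{lem:bottom}
$\Psi_1$ is negligible.
\end{lemma}

\begin{proof}
For a level $0$ move $xx'$, let $\varphi_{xx'}(t)=\Psi_{1,x}(t)$ if
$|w_1(x')\oplus w_1(t)|>|w_1(x)\oplus w_1(t)|$, and let $\varphi_{xx'}(t)=0$
otherwise. By \eqref{eq:lip}, $\Lip(\varphi_{xx'})\le1/m$.

Fix a $0$-typical $x$ and a terminal $t$, and let $D=w_1(x)\oplus w_1(t)$. If
$|D|>\varepsilon N$, then $\Psi_1$ vanishes at $t$ for $x$ and all its neighbors.
Otherwise, choose a move $xx'$ according to the weights. Its word is uniform in
$A_1(x)^b$, so each toggle applied to $D$ is a removal with conditional
probability at most $2\varepsilon N/(N/3)=6\varepsilon$. The probability of at
least $b/2$ removals is at most $2^b(6\varepsilon)^{b/2}\le\eta$. Outside this
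event, $\varphi_{xx'}(t)=\Psi_{1,x}(t)$ and $\varphi_{x'x}(t)=0$. Hence
$\|\Psi_{1,x}-\dv_x\|_\infty\le2\eta$, and Lemma~\ref{lem:div} applies.
\end{proof}

The next lemma uses the girth of $U$. It lets us restrict attention to the
terminals that have the same marker as $x$.

\begin{lemma}\label{lem:tree}
Let $1\le j\le J$. Suppose that for every $x$ we have $\|E_x\|_\infty=\tO(q)$ and
$\Lip_X(E_x)=\tO(1/(m2^j))$. Suppose also that $|E_x(t)|=O(1/m)$ when
$u_j(t)=u_j(x)$, and that $E_x(t)=0$ when $\dist(u_j(x),u_j(t))>2q^5$. Then $E$
is negligible.
\end{lemma}

\begin{proof}
Replace $E$ by $\mathrm{sign}(E)\max\{|E|-C/m,0\}$, with $C$ a large constant. By
\eqref{eq:sup} this changes $\langle E\rangle$ by $O(\alpha/m)$. The hypotheses
still hold, and now $E_x(t)=0$ when $u_j(t)=u_j(x)$.

For a level $j$ move $xx'$, write $u,u',v$ for the $j$th markers of $x,x',t$. Let
$\varphi_{xx'}(t)=E_x(t)$ if $\dist(u',v)>\dist(u,v)$, and let
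$\varphi_{xx'}(t)=0$ otherwise. The ball of radius $2q^5+1$ around $u$ is a tree,
and $\varphi_{xx'}$ is obtained from $E_x$ by setting it to zero on the branch
that contains $u'$. Since $E_x$ vanishes at the root,
$\Lip_X(\varphi_{xx'})=\tO(1/(m2^j))$.

Fix a typical $x$ and a terminal $t$. If $\dist(u,v)>2q^5+1$, then $E_x(t)$ and
all terms of $\dv_x(t)$ vanish. Otherwise all neighbors $u'$ of $u$, except at
most one, are farther from $v$ than $u$ is. For them $\varphi_{xx'}(t)=E_x(t)$
and $\varphi_{x'x}(t)=0$. By (G1), $\|E_x-\dv_x\|_\infty=\tO(q\eta)$, and
Lemma~\ref{lem:div} applies.
\end{proof}

\subsection{From one level to the next}

Fix $1\le j\le J$. In this subsection, moves and the terms good, typical and
foreign all refer to level $j$. We write $u=u_j(x)$ and $u'=u_j(x')$. Define
\begin{gather*}
Q=\frac{\Psi_{j+1}(1-c_j)}{\rho_j},\qquad
\kappa=\frac{|\{s\in w_j(x)\oplus w_j(t):p_s(u)=m\}|}{N\mu_m},\qquad
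\xi=\chi\Big(\frac{4\,\dist(u,u_j(t))}{m}\Big),
\end{gather*}
where $Q=0$ if $\rho_j\le\varepsilon/4$. By \eqref{eq:cut}, $Q_x$ is bounded by a
constant and $\Lip_X(Q_x)=\tO(1/(N2^j))$. We split
\[
\Psi_{j+1}-\Psi_j=Q\rho_j=H'+H'',\qquad
H'=Q(\rho_j-\kappa)\xi,\qquad H''=Q\big(\rho_j(1-\xi)+\kappa\xi\big).
\]
Both families are bounded by $q^{O(1)}$. The key test will handle $H''$, and the
telescoping test will handle $H'$.

\begin{claim}\label{cl:smooth}
If $x$ is good, then $H'_x$ and $H''_x$ are bounded by a constant and have
$\Lip_X=\tO(1/(m2^j))$.
\end{claim}

\begin{proof}
By (M1), $\kappa\le2$. Also $\Lip_X(\xi)\le4/(m2^j)$. So it is enough to consider
$\kappa\xi$. A move of $t$ can change $\kappa$ only if it has level $j-1$, and
such a move does not change $\xi$. If $\xi\ne0$, the lamps that it toggles are
open at a marker within distance $m/2$ of $u$. They have depth at most $m/2$ at
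$u$, so $\kappa$ does not change either. Hence $\Lip_X(\kappa\xi)\le8/(m2^j)$.
\end{proof}

\begin{lemma}\label{lem:foreign}
$H''$ is negligible.
\end{lemma}

\begin{proof}
Let $B_{xx'}$ be the set of terminals behind $xx'$, and define
\[
\varphi_{xx'}(t)=H''_x(t)\cdot\max\Big\{0,\ 1-\frac{8\,d_X(t,B_{xx'})}{2^jm}\Big\}.
\]
The distance to the empty set is taken to be infinite. By Claim~\ref{cl:smooth},
these functions satisfy the bounds required in Lemma~\ref{lem:div}.

Fix a typical $x$ and a terminal $t$. We may assume that $H''_y(t)\neq0$ for some
$y$ equal or adjacent to $x$, since otherwise $H''_x(t)=\dv_x(t)=0$. Then
$c_{j+1}\ne0$ at $(y,t)$, and so
$|w_{j+1}(x)\oplus w_{j+1}(t)|\le\varepsilon N/2+b\le\varepsilon N$. Moreover
$\xi<1$ or $\kappa>0$ at $(y,t)$. In the first case
$\dist(u,u_j(t))>m/4-1>m/8$. In the second case, since $w_j(y)=w_j(x)$, the set
$w_j(x)\oplus w_j(t)$ contains a lamp of depth at least $m-1$ at $u$. So $t$ is
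foreign to $x$.

By (G3), $t$ is behind all the moves $xx'$ except for weight $\eta$. For each of
these moves $\varphi_{xx'}(t)=H''_x(t)$, and $\varphi_{x'x}(t)=0$ by
Lemma~\ref{lem:separation}. With (G1) this gives
$\|H''_x-\dv_x\|_\infty=O(\eta)$.
\end{proof}

We turn to $H'$. The next lemma is where an edge is made to pay for many lamps
at once.

\begin{lemma}\label{lem:V}
For each move $xx'$ between good states there is a function $\tilde V_{xx'}$ on
$T$ with the following properties.
\begin{itemize}
\item $\tilde V_{xx'}(t)=V(w_j(x)\oplus w_j(t);u,u')$ if $u_j(t)\in\{u,u'\}$.
\item $\tilde V_{xx'}(t)=0$ if $\dist(u_j(t),\{u,u'\})\ge2q^5$.
\item $\tilde V_{x'x}=-\tilde V_{xx'}$, $\|\tilde V_{xx'}\|_\infty=\tO(q)$, and
$\Lip_X(\tilde V_{xx'})=\tO(1/(m2^j))$.
\end{itemize}
\end{lemma}

\begin{proof}
The first two items prescribe the function on two sets of terminals, and the
prescribed values change sign when the move is reversed. A real-valued function
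on a subset of a metric space extends to the whole space with the same Lipschitz
constant and sup norm. So it suffices to verify the Lipschitz bound for the
prescribed values.

The two sets are at distance at least $2^jq^5$ from each other, and
$|V|=\tO(q)$. This settles pairs with one terminal in each set. Now let $t,t'$ be
in the first set, write $d_X(t,t')=2^jy$, and take a shortest path between them.
We show that each $V_a$ changes by $\tO(y/m)$.

Let $a=0$. By \eqref{eq:g}, one toggle changes $S_0$ by $\tO(r_1/N)=\tO(1/m)$. So
$V_0$, regarded as a function on all of $T$, changes by $\tO(1/m)$ along an edge
of level $j-1$, and does not change along edges of other levels. This gives the
bound.

Let $a\in\{1,2\}$. If $y\ge\tau_a$, the change is at most $2C_a=\tO(y/m)$ by
\eqref{eq:scales}. Suppose that $y<\tau_a$, so that the path has no long edge.
The walk of $u_j$ along the path, together with the edge $uu'$, spans a subtree
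that contains $u$ and has $\tau\le y+1$ edges. A lamp $s$ affects the change in
$S_a$ only if $p_s(u)\ge r_a$ and $s$ is open somewhere in this subtree. There
is no such lamp if $y<1$, so assume $y\ge1$, and hence $\tau\le2y$. By
\eqref{eq:g}, each such lamp contributes at most $\tO(p_s(u)/N)$, which is at
most $\tO(p_s(u)^2/(r_aN))$. By (M2) and \eqref{eq:scales}, the total is
\[
\tO\Big(\frac{y^2}{r_aN}\Big)\le\tO\Big(\frac{y\,\tau_a}{r_aN}\Big)=\tO(y/m).
\]
Truncation does not increase the change.
\end{proof}

\begin{lemma}\label{lem:telescope}
$H'$ is negligible.
\end{lemma}

\begin{proof}
Let $\varphi_{xx'}=\frac12Q_x\tilde V_{xx'}$. Its Lipschitz constant is
$\tO(1/(m2^j))+\tO(q/(N2^j))=\tO(1/(m2^j))$. For typical $x$,
\[
\dv_x=\sum_{x'}\omega_{xx'}\,\frac{Q_x+Q_{x'}}2\,\tilde V_{xx'} .
\]
The only factor of $Q$ that differs between $x$ and $x'$ is $c_{j+1}$, so
$\|Q_x-Q_{x'}\|_\infty=O(b/N)$. Define
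$G_x=Q_x\sum_{x'}\omega_{xx'}\tilde V_{xx'}$ for typical $x$, and $G_x=H'_x$ for
the other states. For typical $x$ we have $\|G_x-\dv_x\|_\infty=\tO(q/N)$. By
Lemma~\ref{lem:div}, $G$ is negligible.

It remains to consider $E=H'-G$, which is zero at the states that are not
typical. Let $x$ be typical. By Claim~\ref{cl:smooth} and Lemma~\ref{lem:V}, we
have $\|E_x\|_\infty=\tO(q)$ and $\Lip_X(E_x)=\tO(1/(m2^j))$, and $E_x(t)=0$ when
$\dist(u,u_j(t))>2q^5$. If $u_j(t)=u$, then $\xi=1$, and (G2) says that
$\sum_{x'}\omega_{xx'}\tilde V_{xx'}(t)$ is within $1/m$ of $\rho_j-\kappa$.
Hence $|E_x(t)|=O(1/m)$. By Lemma~\ref{lem:tree}, $E$ is negligible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stretch}]
The function $\Psi_{J+1,x}$ equals $1$ at $t=x$. By \eqref{eq:pendant} and
\eqref{eq:cut},
\[
|\langle\Psi_{J+1}\rangle-1|=\tO\Big(\frac{\alpha m}{N2^J}\Big)=\tO(\alpha/m).
\]
On the other hand, $\Psi_{J+1}=\Psi_1+\sum_{j=1}^J(\Psi_{j+1}-\Psi_j)$. By
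Lemmas~\ref{lem:bottom}, \ref{lem:foreign} and~\ref{lem:telescope}, this is a sum
of $2J+1=O(\log q)$ negligible families. Therefore $1=\tO(\alpha/m)$, that is,
$\alpha\ge q^4/(\log q)^{O(1)}$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:good}}\label{sec:good}

The set of states does not depend on the random choices. We show that, over a
uniform state $x$ and the choice of permutations and words, $x$ fails to be
$j$-good with probability $q^{-\omega(1)}$. Summing over $j$, we can then fix an
outcome in which, for every $j$, only a $q^{-\omega(1)}$ fraction of the states
are not $j$-good. The lemma follows, because level $0$ moves preserve
$0$-goodness, and a state has at most $\Delta=q^{O(1)}$ moves at each higher
level.

We use twice that a vertex of a $\Delta$-regular graph lies in at most
$\Delta^{2h}$ subtrees with $h$ edges. Indeed, each such subtree is traced by a
closed walk of length $2h$.

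\medskip\noindent
{\bf Property (M1):} The sites of a uniform marker are independent and uniform.
By \eqref{eq:mu}, $N\mu_i=\Omega(q^2/\log q)$ for all $i$. By Chernoff's bound,
(M1) fails with probability $q^{-\omega(1)}$. This property depends only on the
sites. So from now on we fix $j\ge1$ and a state $x$ all of whose markers satisfy
(M1). Put $u=u_j(x)$ and $\beta=|A_{j+1}(x)|/N\ge1/3$.

\medskip\noindent
{\bf Property (M2):} We use the Carne--Varopoulos bound \cite{Car85,Var85}: if
$P$ is a symmetric stochastic matrix and $\sigma,\sigma'$ are at distance at
least $p$ in its transition graph, then $P^k(\sigma,\sigma')\le2e^{-p^2/(2k)}$.

Fix $a$ and $\tau\le2\tau_a$. The subtrees of $U$ with $\tau$ edges that contain
$u$ are the lifts of the corresponding subtrees of $G_0$. Fix one subtree of
$G_0$. Let $I_s$ be the indicator that $p_s(u)\ge r_a$ and that $s$ is open
somewhere in the lift. These indicators are independent. Along each path from
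$u$ in the lift, the site of $s$ follows the Markov chain $P$. So for
$p=p_s(u)\ge r_a$ we have $\Pr[I_s=1]\le2\tau|\Lambda|e^{-p^2/(2\tau)}$, and
\[
\Ex\,e^{I_sp^2/(4\tau)}\le1+2\tau|\Lambda|e^{-p^2/(4\tau)}\le1+1/N,
\]
since $p^2/(4\tau)\ge(\log^2q)/8$ by \eqref{eq:scales}. By Markov's inequality,
$\sum_sI_sp_s(u)^2>4\tau^2\log^2q$ has probability at most $e^{1-\tau\log^2q}$. A
union bound over $a$, $\tau$ and the subtrees gives the failure probability
$2\sum_{\tau\ge1}\Delta^{2\tau}e^{1-\tau\log^2q}=q^{-\omega(1)}$.

\medskip\noindent
{\bf Property (G1):} Each weight is at most $3^b/\Delta\le\eta$. Given $U$, the
$\Delta$ edges at $u$ have independent words, and each gives a move with
probability $\beta^b$. So the total weight is an average of $\Delta$ independent
variables in $[0,3^b]$ with mean $1$. By Hoeffding's inequality, (G1) fails with
probability at most $2\exp(-2\Delta\eta^2/9^b)\le2\exp(-2q^8)$.

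\medskip\noindent
{\bf Property (G2):} Fix $D$ and an edge of $G_0$ at the projection of $u$. Let
$u'$ be the corresponding random neighbor of $u$. For a lamp of depth $i$ at $u$,
the expected change of $g_a$ is
\[
\frac{\mu_{i+1}}{2\mu_i}\cdot\frac{2\theta^a_{i+1}}{N\mu_{i+1}}
-\frac12\cdot\frac{2\theta^a_i}{N\mu_i}
=\frac{\theta^a_{i+1}-\theta^a_i}{N\mu_i},
\]
where the first term is absent for $i=m$ and the second is zero for $i=0$. The
sum over $a$ equals $1/N$ for $i<m$, and equals $1/N-1/(N\mu_m)$ for $i=m$. Hence
\begin{equation}\label{eq:mean}
\Ex[S_0+S_1+S_2]=\frac{|D|}N-\frac{|\{s\in D:p_s(u)=m\}|}{N\mu_m}.
\end{equation}

Next we show that truncation rarely matters. By (M1),
$|\Ex S_a|\le2\sum_i|\theta^a_{i+1}-\theta^a_i|\le4$. The terms of $S_a$ are
independent. The term of a lamp of depth $i$ is $O((i+1)\log q/N)$ in absolute
value, and it is zero if $i>r_{a+1}$. By (M1) and \eqref{eq:mu}, the squares of
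these bounds sum to
\[
\sum_{i\le r_{a+1}}O\Big(N\mu_i\,\frac{(i+1)^2\log^2q}{N^2}\Big)
=O\Big(\frac{r_{a+1}^2\log^2q}{N}\Big)=O\Big(\frac{C_a^2}{\log^2q}\Big).
\]
By Hoeffding's inequality, $\Pr[|S_a|>C_a]\le e^{-\Omega(\log^2q)}$. Since
$|S_a|\le q^{O(1)}$ always, $\Ex V$ differs from \eqref{eq:mean} by
$q^{-\omega(1)}$.

Finally, $\sum_{x'}\omega_{xx'}V(D;u,u')$ is an average of $\Delta$ independent
variables, one for each edge at $u$. The variable equals $\beta^{-b}V(D;u,u')$ if
the edge gives a move, and $0$ otherwise. It has mean $\Ex V$ and is bounded by
$3^b\cdot3q\log^2q$. As $\Delta/9^b\ge q^{20}$, Hoeffding's inequality shows that
the average deviates from $\Ex V$ by more than $1/(2m)$ with probability at most
$e^{-q^9}$. We take a union bound over the $2^N$ sets $D$.

\medskip\noindent
{\bf Property (G3):} Fix $U$, so that only the words are random. Whether $t$ is
foreign to $x$, and whether it is behind a given move, depends on $t$ only
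through the triple
\[
(v_0,w,D)=\big(u_j(t),\ w_j(t),\ w_{j+1}(x)\oplus w_{j+1}(t)\big).
\]
There are at most $|U|4^N=2^{\tO(N)}$ triples, and we consider only those with
$|D|\le\varepsilon N$. Every set that arises below differs from $D$ by at most
$bm$ toggles, so it has size at most $2\varepsilon N$. Thus toggling a fresh
uniform lamp is a removal with probability at most $2\varepsilon=2^{-44}$. Call a
vertex $v$ of the labeled ball \emph{low} if
$|D_v|\le b+\min_{v'\in[v_0,v]}|D_{v'}|$.

\begin{claim}
With probability at least $1-2^{-N}$, every triple has at most $(\Delta+1)N^2$
low vertices.
\end{claim}

\begin{proof}
Grow a subtree from $v_0$ as follows. While it has fewer than $N^2$ edges and
some low vertex $v$ is at distance $k\ge2$ from it, add the path to $v$. This
path starts at an ancestor $v'$ of $v$, and $|D_v|\le|D_{v'}|+b$. So at least
$(k-1)b/2\ge kb/4$ of its $kb$ toggles are removals. If the process stops with
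fewer than $N^2$ edges, then every low vertex is within distance $1$ of the
subtree, and the bound holds.

Otherwise there is a subtree containing $v_0$, with $h\ge N^2$ edges, in which at
least a quarter of the toggles are removals. For a fixed subtree, distinct edges
have distinct keys. Revealing their words from the root downwards, we see that
this event has probability at most $2^{hb}(2\varepsilon)^{hb/4}=2^{-10hb}$. There
are at most $\Delta^{2h}\le2^{9hb}$ such subtrees. The claim follows by summing
over $h\ge N^2$ and over the triples.
\end{proof}

Now fix a triple that is foreign to $x$, and condition on the labels of its ball.
Suppose that it has at most $(\Delta+1)N^2$ low vertices. The $\Delta$ words that
$x$ uses at $u$ have keys that do not occur in the ball, so they are still
independent and uniform. Say that such a word $F$ \emph{fails} if
$|D_v\oplus F|\le\min_{v'\in[v_0,v]}|D_{v'}|$ for some $v$. In that case $v$ is
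low, because $|D_v|\le|D_v\oplus F|+b$. Also $|D_v\oplus F|\le|D_v|$, so at least
$b/2$ of the toggles of $F$ applied to $D_v$ are removals. Hence $F$ fails with
probability at most
\[
(\Delta+1)N^2\cdot2^b(2\varepsilon)^{b/2}\le2^{-15b}\le\tfrac12\eta3^{-b}.
\]
By Hoeffding's inequality, more than an $\eta3^{-b}$ fraction of the $\Delta$
words fail with probability at most
$\exp(-\Delta\eta^2/(2\cdot9^b))\le\exp(-q^8/2)$. This is small enough for a
union bound over the $2^{\tO(q^6)}$ triples. Each move has weight at most
$3^b/\Delta$, so the moves whose words fail have total weight at most $\eta$.
This proves (G3) and completes the proof of Lemma~\ref{lem:good}. \qed

\end{document}
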